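# Separatrix splitting for the rapidly forced pendulum without a non-degeneracy assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the splitting of separatrices of $\ddot x=(1+\mu g(t/\varepsilon))\sin x$. The known asymptotic formulas require a Stokes constant to be non-zero. We remove this hypothesis. For every smooth, zero-mean, non-constant periodic $g$ and all but finitely many $\mu$ in any bounded interval, we obtain an asymptotic formula with non-zero leading term, and hence transversality. The proof gives a complete Gevrey expansion of the splitting. It then shows that when the Melnikov term is absent, the expansion diverges and therefore cannot vanish.

## 1. Results

### Setting

Consider
$$H=\tfrac12\dot x^2+(1+\mu g(\tau))(\cos x-1),\qquad \tau=t/\varepsilon .$$
Throughout, $g=\sum g_ke^{ik\tau}$ is real and $C^\infty$, with zero mean and minimal period $2\pi$. Other periods are obtained by rescaling $\varepsilon$.

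The set $G=\{k:g_k\ne0\}$ is symmetric and generates $\mathbb Z$. Let $n_k$ be the least number of elements of $G$, with repetitions allowed, whose sum is $k$. Put $n_0=0$ and $n=n_1$.

Let $x_0(u)=4\arctan e^u$. The unstable and stable manifolds of the saddle are graphs $x=x_0(u)$, $\dot x=x_0'+\partial_uT^{\rm u,s}/x_0'$, where $T^{\rm u,s}(u,\tau)$ solve
$$\varepsilon^{-1}T_\tau+T_u=-\tfrac18\cosh^2u\;T_u^2+2\mu g/\cosh^2u.\tag{1}$$
The splitting is measured by $\partial_u\Delta$, where $\Delta=T^{\rm u}-T^{\rm s}$. Its zero curves are the primary homoclinic orbits. Let $\lambda>0$ be the Floquet exponent of the saddle, and put
$$Y=\frac{\pi}{2\varepsilon}.$$

### Previous results

For analytic $g$ and bounded $\mu$, Baldomá, Fontich, Guardia and Seara [2] proved
$$\partial_u\Delta=2\varepsilon^{-2}e^{-Y}\Big[\operatorname{Im}\big(\chi(\mu)e^{i(\tau-u/\varepsilon)}\big)+\mathcal R\Big],\tag{2}$$
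with $\mathcal R=O(|\mu|/|\log\varepsilon|)$. Here $\chi$ is the Stokes constant of the inner equation; see also [4].

Baldomá, M.-Seara and Moreno [1, Theorems 2.4 and 2.5] proved, for small $\mu$, that
$$\chi=\chi_n\mu^n+O(\mu^{n+1}),\qquad \mathcal R=O\big(|\mu|^n/|\log\varepsilon|+|\mu|e^{-Y}\big).$$
They deduce asymptotics and transversality **provided $\chi_n\neq0$**, and they give formulas for $\chi_n$ when $n\le2$. They leave open the case $\chi_n=0$, which occurs for $g=\cos2\tau+\cos3\tau-2\cos4\tau$.

Recently Gulkanov [8] proved a positivity result for the linear response of $\chi$ around a $\pi$-periodic forcing with non-negative Fourier coefficients. For the standard map a complete asymptotic expansion is known [5]. Gevrey growth and divergence of such expansions have been observed numerically for maps [3, 7].

### New results

Fix arbitrary $\mu_0,u_0>0$. Below, $\varepsilon>0$ is small, $|\mu|\le\mu_0$, $|u|\le u_0$ and $\tau\in\mathbb R$.

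**Theorem A (complete expansion).** We have $\lambda=1+O(\varepsilon^2\mu^2)$ and
$$\Delta=\mathrm{const}+\frac2\varepsilon\sum_{k\ge1}e^{-kY/\lambda}\operatorname{Re}\big(A_k(\varepsilon,\mu)e^{ik\Phi}\big),\qquad |A_k|\le C^k\min(1,|\mu|)^{n_k}.\tag{3}$$
The phase $\Phi$ is real, and the three functions $\Phi-\tau+u/\varepsilon$, $\Phi_\tau-1$ and $\varepsilon\Phi_u+1$ are $O(\varepsilon|\mu|)$.

There are functions $\chi_{k,m}(\mu)=O(\mu^{n_k})$, holomorphic for $|\mu|<\mu_0+1$, such that for all $M\ge0$
$$\Big|A_k-\sum_{m<M}\chi_{k,m}(\mu)\varepsilon^{2m}\Big|\le C_k^{M+1}(2M)!\,\varepsilon^{2M}|\mu|^{n_k}.\tag{4}$$

In particular, (2) holds with $\chi=\chi_{1,0}$ and
$$\mathcal R=O\big(\varepsilon^2|\mu|^n+\varepsilon|\mu|^{n+1}+|\mu|e^{-Y}\big).$$

**Theorem B (the expansion never vanishes).** Let $k=1$, or more generally let $k\ge1$ satisfy $n_l\ge n_k$ for $0<l<k$. Let $c_{k,m}$ be the coefficient of $\mu^{n_k}$ in $\chi_{k,m}$. The series $\sum_mc_{k,m}\varepsilon^{2m}$ equals $4\pi kg_k\neq0$ if $n_k=1$. It has radius of convergence zero if $n_k\ge2$.

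These two theorems give the main result, which needs no non-degeneracy hypothesis on $g$.

**Theorem C (unconditional asymptotics).** Consider any of the following regimes.

1. $\mu\in[-\mu_0,\mu_0]$ is fixed, outside a finite set. This includes every sufficiently small $\mu\ne0$. Put $k=1$.
2. $\mu=b\varepsilon^p$ with $b\ne0$ and $p>0$, outside a finite set of pairs $(b,p)$. Put $k=1$.
3. $\mu=\pm e^{-bY}$ with $b>0$ outside a finite set. Let $k\ge1$ minimise $k+bn_k$.

Then there are a constant $K\ne0$ and integers $j,m\ge0$ such that, as $\varepsilon\to0$,
$$\partial_u\Delta=\mu^j\varepsilon^{2m-2}e^{-kY}\Big[\operatorname{Im}\big(Ke^{ik(\tau-u/\varepsilon)}\big)+o(1)\Big].$$
For small $\varepsilon$ there are exactly $2k$ primary homoclinic orbits, and all are transverse.

We make no claim at the exceptional parameters, and we give no general bound on $m$. For two classes of forcings, however, we can show that the hypothesis of [1] always holds.

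**Theorem D.** If $g$ is a trigonometric polynomial, then $\chi_n$ is a linear combination, with strictly positive coefficients, of all monomials $g_{k_1}\cdots g_{k_n}$ with $k_i\in G$ and $\sum k_i=1$. Hence $\chi_n\ne0$ if all $g_k\ge0$, and also if $G=\{\pm p,\pm q\}$.

The last case contains the forcing $A\sin p\tau+B\cos q\tau$ that [1] derives from Arnold's example, for all coprime $p,q$ and all $AB\ne0$. There $\chi_n$ is a number times a monomial in $A,B$. The genericity argument of [1, Proposition 2.9] needs this number to be non-zero, which Theorem D supplies.

### Method

The Hamilton–Jacobi framework follows [10, 2]. For Theorem A we replace matching by approximations that are holomorphic in $\varepsilon^2$ on shrinking discs.

For Theorem B we construct two sums of the series and compute their exponentially small difference. One term of this difference is separated from all others by parity in $\varepsilon$. It is the product of two series of lower order in $\mu$, so induction applies. This is in the spirit of Écalle's parametric resurgence, applied to the pendulum in [9], and of wall-crossing identities [11].

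Theorem D uses positivity of Borel transforms, as in [6, 8].

## 2. Two tools

Put $u=i\pi/2+\varepsilon z$, $T=\psi/\varepsilon$, and
$$y=\operatorname{Im}z,\qquad s=\frac{\sinh\varepsilon z}{\varepsilon},\qquad V=\frac2{s^2},\qquad P=\frac{i\pi}{\varepsilon}.$$
Equation (1) becomes
$$\psi_\tau+\psi_z=\tfrac18s^2\psi_z^2-\mu gV.\tag{5}$$
It is even in $\varepsilon$, $P$-periodic in $z$, and singular on $P\mathbb Z$. Real $u$ corresponds to $y=-Y$. We write $f_k$ for Fourier coefficients in $\tau$, and $\langle f\rangle=f_0$.

### Corridors

Fix $\kappa=1+u_0$. A *corridor* is a set
$$\Omega=\{z:\ y\in J,\ x_-(y)\le\operatorname{Re}z\le x_+(y)\},$$
where $x_-\le x_+$ are $\kappa$-Lipschitz. Either $J=\mathbb R$, and we allow $x_\pm\equiv\pm\infty$, or $J$ is a compact interval and $x_-=x_+$ at its endpoints. A *path* is a corridor with $x_-=x_+$. Functions on a corridor are continuous, and holomorphic in its interior.

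A *weight* is a function $W>0$ such that
$$W(\zeta)\le C_We^{\frac34|\operatorname{Im}(\zeta-z)|}W(z)$$
whenever $z$ and $\zeta$ lie on a common path in $\Omega$. Put $\|f\|_W=\sum_k\sup_\Omega|f_k|/W$. Then $\|f\tilde f\|_{W\tilde W}\le\|f\|_W\|\tilde f\|_{\tilde W}$.

Define $(\mathcal Gf)_0=0$ and
$$(\mathcal Gf)_k(z)=\int^ze^{ik(\zeta-z)}f_k(\zeta)\,d\zeta .$$
The integral runs along a path from the upper end of $\Omega$ if $k>0$, and from the lower end if $k<0$. Put $\mathcal Kf=f-\partial_\tau\mathcal Gf$. Then $\psi=\mathcal Gf+\int f_0\,dz$ satisfies
$$\psi_\tau+\psi_z=f,\qquad \psi_z=\mathcal Kf.\tag{6}$$

**Lemma 1.** The operators $\mathcal G$, $\partial_\tau\mathcal G$ and $\mathcal K$ are bounded for $\|\cdot\|_W$, with bounds depending only on $\kappa$ and $C_W$.

Let $\Gamma\subset\Omega$ be a path with $y_1\le y\le y_2$. The *boundary terms* $\mathcal G_\Omega f-\mathcal G_\Gamma f$ and $\mathcal K_\Omega f-\mathcal K_\Gamma f$ have norm $O(\|f\|_1)$ for the weight $e^{-(y-y_1)/2}+e^{-(y_2-y)/2}$. An end shared by $\Gamma$ and $\Omega$ contributes no term.

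*Proof.* Two paths from $z$ to an infinite end are joined at height $y'$ by a segment of length $O(|y'|)$, on which the integrand is $O(e^{-|y'|/4})$. By Cauchy's theorem the integral is independent of the path. The bounds follow from $|k|\int_0^\infty e^{-(|k|-3/4)r}dr\le4$.

The $k$-th mode of $\mathcal G_\Omega f-\mathcal G_\Gamma f$ is $(\mathcal G_\Omega f)_k(z_*)e^{ik(z_*-z)}$, where $z_*$ is the end of $\Gamma$ at which that integration starts. This gives the last two assertions. ∎

### Local functions

Let $f$ be defined on a set of small $\varepsilon\in\mathbb C$ accumulating at $0$, with values in a Banach space. Call $f$ *local* if, for all integers $R\ge R_0$, there are bounded **even** holomorphic functions $f^{[R]}$ on $|\varepsilon|<1/R$ with
$$|f^{[R+1]}-f^{[R]}|\le Ce^{-c_0R},\qquad |f-f^{[R]}|\le Ce^{-c_0R}$$
wherever these differences are defined. Here $c_0>0$. Sums, products and exponentials of local functions are local.

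**Lemma 2.** A local function has an expansion $\hat f=\sum f_m\varepsilon^{2m}$ such that, for $|\varepsilon|<1/R_0$ and all $M$,
$$\Big|f-\sum_{m<M}f_m\varepsilon^{2m}\Big|\le C^{M+1}(2M)!\,|\varepsilon|^{2M}.$$

*Proof.* Put $d_{R_0}=f^{[R_0]}$ and $d_R=f^{[R]}-f^{[R-1]}$. The coefficient of $\varepsilon^{2m}$ in $d_R$ is $O(e^{-c_0R}R^{2m})$. Let $f_m$ be the sum of these coefficients over $R$.

Let $R_*$ be the largest integer less than $1/|\varepsilon|$. The quantity $C(M+1)e^{-c_0R}(R|\varepsilon|)^{2M}$ bounds:

- the Taylor remainder of $d_R$ if $R\le R_*$, by Schwarz's lemma;
- the Taylor polynomial of $d_R$ if $R>R_*$;
- the error $f-f^{[R_*]}$ if $R=R_*+1$.

Now use $\sum_Re^{-c_0R}R^{2M}\le C^{M+1}(2M)!$. ∎

## 3. Proof of Theorem A

Allow complex $|\mu|\le\mu_0+1$. All constructions are holomorphic in $\mu$. We take a constant $\rho$ large, and then $\varepsilon$ small.

### Step 1. The manifolds

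Put $d(y)=\operatorname{dist}(y,2Y\mathbb Z)$ and
$$\Omega^{\rm u,s}=\{\pm\operatorname{Re}z\le\kappa(d(y)-\rho)\}.$$
Let $\Diamond$ be the component of $\Omega^{\rm u}\cap\Omega^{\rm s}$ containing $-iY$. It is a rhombus with top vertex $-i\rho$, and it contains the points corresponding to real $|u|\le u_0$.

Put $\beta=|\varepsilon|+1/|s|$. We have
$$|s|\ge\tfrac2\pi\operatorname{dist}(z,P\mathbb Z),\qquad (s'/s)^2=\varepsilon^2+s^{-2}.$$
Hence $\beta\le C/\rho$ on $\Omega^{\rm u,s}$, and the gradients of $\log|s|$ and $\log\beta$ are at most $\beta$. So $\beta$ and $W=\beta|s|^{-2}$ are weights with $C_W=1$.

Since $|V'|\le4W$ and $|s|^2W^2=\beta W$, the equation
$$w=-\mu\mathcal G(gV')+\tfrac18\mathcal K(s^2w^2)\tag{7}$$
is a contraction on a ball $\|w\|_W\le C|\mu|$. Call its solutions $w^{\rm u,s}$.

Integration by parts gives $\mathcal G(gV')=\mathcal K(gV)$ on $\Omega^{\rm u,s}$. By (6), $w^{\rm u,s}=\psi^{\rm u,s}_z$ for solutions $\psi^{\rm u,s}$ of (5). For real $\mu$, uniqueness and reflection show that $w^{\rm u,s}$ are real on the lines $y=0$ and $y=-Y$.

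For real $u$ we get $T_u=O(\varepsilon\cosh^{-2}u)$. Thus $\dot u=1+O(\varepsilon)$ on the two invariant graphs, and their orbits tend to the saddle as $t\to\mp\infty$. They are therefore the unstable and stable manifolds.

### Step 2. First integrals

Put
$$\Psi=\psi^{\rm u}-\psi^{\rm s},\qquad\delta=\Psi_z,\qquad B=\tfrac18s^2(w^{\rm u}+w^{\rm s}).$$
Then $\Psi_\tau+(1-B)\Psi_z=0$ and $\|B\|_\beta\le C|\mu|$. The zero mode of (7) gives $|B_0|\le C|\mu|^2\beta^2$.

On $\Diamond$, solve the contraction
$$\gamma=\mathcal K(B(1+\gamma)).\tag{8}$$
Since $\gamma_0=B_0+\langle B\gamma\rangle$, we get
$$\|\gamma\|_\beta\le C|\mu|,\qquad|\gamma_0|\le C|\mu|^2\beta^2.\tag{9}$$
Set
$$\mathcal C=\mathcal G(B(1+\gamma))+\int_{-iY}^z\gamma_0,\qquad\Theta=z-\tau+\mathcal C.$$
By (6), $\mathcal C_z=\gamma$ and $\Theta_\tau+(1-B)\Theta_z=0$.

Repeat this construction on $\Omega^{\rm u}$ with $B^{\rm u}=\frac14s^2w^{\rm u}$. It gives $\gamma^{\rm u}$ satisfying (9), and a function $\Theta^{\rm u}$ that is constant along orbits in the unstable manifold.

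The function $\gamma_0^{\rm u}$ is bounded and $P$-periodic. As $\operatorname{Re}z\to-\infty$, it therefore converges exponentially to a limit $\gamma_\infty=O(\varepsilon^2\mu^2)$, and
$$\int_{-iY}^{iY}\gamma^{\rm u}_0\,dz=2iY\gamma_\infty.\tag{10}$$
Along an unstable orbit, $(1+\gamma_\infty)u-t$ stays bounded as $t\to-\infty$. Since $x\sim4e^u$, we obtain $1/\lambda=1+\gamma_\infty$.

### Step 3. Fourier expansion

The Jacobian of $(\Psi,\Theta)$ vanishes. Hence, for $k\ge1$,
$$\Upsilon_k=\frac1{ik}\langle\Psi_\tau e^{ik\Theta}\rangle=\frac ik\big\langle(1-B)\,\delta\,e^{ik\Theta}\big\rangle\tag{11}$$
does not depend on $z\in\Diamond$.

For real $\mu$ and real $|u|\le u_0$, the function $\mathcal C$ is real, and $\mathcal C,\mathcal C_\tau,\mathcal C_z$ are $O(\varepsilon|\mu|)$. So $\Psi$ is a periodic function of $\varphi=-\Theta-iY=\tau-u/\varepsilon-\mathcal C$. Its Fourier series is
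$$\Psi=\mathrm{const}+2\operatorname{Re}\sum_{k\ge1}\Upsilon_ke^{-kY}e^{ik\varphi}.\tag{12}$$

Consider the property
$$f_a=O(\mu^{n_a})\quad\text{for every }a\in\mathbb Z.\tag{13}$$
It holds for $\mu g$. It is preserved by $\mathcal G$, by $\mathcal K$, by limits, and by products, since $n_{a+b}\le n_a+n_b$. Thus it holds for $w^{\rm u,s}$, $B$ and $\mathcal C$. By (11), $\Upsilon_k=O(\mu^{n_k})$.

### Step 4. Truncation

Let $R\ge2\kappa\rho$, and let $\varepsilon$ be complex with $|\varepsilon|<1/R$. Replace $\Omega^{\rm u,s}$ by the paths
$$\operatorname{Re}z=\mp\kappa(\rho-|y|)_+,\qquad|y|\le R,$$
and replace $\Diamond$ by the segment $[-iR,-i\rho]$. Equations (7) and (8) have solutions there with the same bounds. These solutions, marked $[R]$, are even and holomorphic in $\varepsilon$.

For $0<\varepsilon<1/R$ the new paths lie in the old corridors. Each difference $f$ considered below satisfies an equation $f=\mathcal K(\tilde Bf)+e$ with $\|\tilde B\|_1\le C/\rho$. Hence $\|f\|\le2\|e\|$ for any weight with $C_W=1$.

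**(a)** For $f=w-w^{[R]}$, the term $e$ is a boundary term. So $f$ is bounded for the weight $e^{-(R-|y|)/2}$. Insert this in (8). It follows that $B$, $\gamma$, $\gamma^{\rm u}$ and $\mathcal C-\mathcal C_0$ differ from their truncations by $O(R^2)$ for that weight. The same argument compares the truncations at $R$ and $R+1$ for complex $\varepsilon$.

**(b)** On the vertical diagonal of $\Diamond$, we have $\delta=\mathcal K(B\delta)$ plus boundary terms. So $\delta$ is bounded for the weight $e^{-d/2}$. There $|s|\le d$ and $B-B^{\rm u}=-\frac18s^2\delta$, so $\gamma-\gamma^{\rm u}$ is bounded for the weight $e^{-d/4}$. The truncated paths share their lower end. Hence the truncation of $\gamma-\gamma^{\rm u}$ is likewise bounded for the weight $e^{-|y|/4}$.

Let $I_-,I_0,I_+$ be the integrals of $\gamma_0^{\rm u}$ between the successive points $-iY,-i\rho,i\rho,iY$.

By (a), $I_0$ is local, and so are the values of $B$, $\delta$ and $\mathcal C-\mathcal C_0$ at $-i\rho$. By (a) and (b), the integral
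$$I=\int_{-iY}^{-i\rho}(\gamma_0-\gamma_0^{\rm u})\,dz$$
is also local. Its approximants integrate the truncated functions from $-iR/2$.

### Step 5. The phase

Put $J=\frac12(I_--I_+)$. For real $\mu$ we have $I_+=-\overline{I_-}$, so $J$ is real. Define $J^{[R]}$ using the truncated functions and the endpoints $\pm iR/2$. By (9) and (a),
$$|J-J^{[R]}|\le C/R,\qquad|J^{[R+1]}-J^{[R]}|\le C/R^2.$$
By evenness and Schwarz's lemma, $J^{[R+1]}-J^{[R]}$ differs from its value at $\varepsilon=0$ by $O(\varepsilon^2)$. Summing over $R<1/\varepsilon-1$ gives $J=J_*+O(\varepsilon)$, where $J_*(\mu)=\lim J^{[R]}|_{\varepsilon=0}$.

Put $\phi=J-J_*$. It vanishes at $\mu=0$, so $\phi=O(\varepsilon|\mu|)$. By (10),
$$\mathcal C_0(-i\rho)=I-\tfrac12I_0+J_*+\phi+iY\gamma_\infty .$$

Define $\Phi=\varphi+\phi$ and $A_k=\Upsilon_ke^{kY\gamma_\infty-ik\phi}$. Then (12) becomes (3). Evaluating (11) at $-i\rho$ gives
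$$A_k=\frac ik\,e^{ik(I-I_0/2+J_*)}\big\langle(1-B)\,\delta\,e^{ik(z-\tau+\mathcal C-\mathcal C_0)}\big\rangle\Big|_{z=-i\rho}.$$
Thus $|A_k|\le C^k$, and $A_k$ is local with values in the bounded holomorphic functions of $\mu$. Lemma 2 gives the expansion. Since $A_k=O(\mu^{n_k})$ for every $\varepsilon$, the same holds for each $\chi_{k,m}$. Schwarz's lemma supplies the powers of $\mu$ in (3) and (4). ∎

## 4. Proof of Theorem B

Fix $k$ as in the theorem and put $N=n_k$. Constants may depend on $N$.

### 4.1. An arithmetic lemma

Write $a=b\oplus c$ if $a=b+c$ and $n_a=n_b+n_c$. By the triangle inequality this partial operation is associative. Call $a\ne0$ *primitive* if there is no decomposition $a=b\oplus c$ with $bc>0$. Our $k$ is primitive.

**Lemma 3.** Let $r>0$ be primitive with $n_r\ge2$. There is a least $j\ge1$ such that $r=(r+j)\oplus(-j)$. For this $j$, both $r+j$ and $-j$ are primitive.

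*Proof.* Split one term off a shortest representation of $r$. The two parts are non-zero and have opposite signs, so $j$ exists.

If $-j=(-j_1)\oplus(-j_2)$ with $j_1,j_2>0$, then $r=(r+j_1)\oplus(-j_1)$. This contradicts minimality.

If $r+j=b_1\oplus b_2$ with $b_1,b_2>0$, then $r=b_1\oplus(b_2-j)$. Also $n_{b_2-j}=n_{b_2}+n_j$, so $b_2\ne j$. The case $b_2>j$ contradicts primitivity of $r$, and the case $b_2<j$ contradicts minimality of $j$. ∎

### 4.2. A linear system

Let $h=\psi_z-\frac18s^2\psi_z^2$ be the unperturbed energy, and put
$$v=(1-s^2h/2)^{1/2},\qquad t(z,h)=\int_0^z\frac{dz}{v}.$$
We regard these as formal series in $h$ with entire coefficients.

With $z$ as time, the equations of motion are $d\tau/dz=1/v$ and $dh/dz=-\mu gV'$. In the variables $\theta=\tau-t(z,h)$ and $h$, a first integral $E$ satisfies $\partial_zE=\mu\sum_cX_cE$, where
$$X_c(z)=g_cV'(z)\,e^{ic(\theta+t)}(\partial_h-t_h\partial_\theta).$$
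We study this equation at the lowest possible order in $\mu$ for each harmonic.

For $n_a\le N$, let $\mathcal D_a$ be the space of operators
$$e^{ia\theta}\sum_{l+m\le n_a}p_{lm}(h)\,\partial_\theta^l\partial_h^m,\qquad p_{lm}\in\mathbb C[h]/(h^{N+1-n_a}).$$
Its norm is the sum of the moduli of the coefficients. If $a=b\oplus c$, composition $\mathcal D_b\times\mathcal D_c\to\mathcal D_a$ is well defined and has norm $O((1+|c|)^N)$.

A *series* is a family $Z=(Z_a)$ with $Z_a\in\mathcal D_a$. We multiply series by
$$(Z\tilde Z)_a=\sum_{a=b\oplus c}Z_b\tilde Z_c.$$
If $Z_0=1$, then $Z$ is inverted by a finite geometric sum.

Put $\omega(z)=(2+|z|)e^{|\varepsilon z|}$. Call $Z(z)$ *tame* if, for every $M$ and uniformly in $\varepsilon$,
$$|Z_a(z)|\le C_M(1+|a|)^{-M}\omega(z)^Ce^{-ay}.\tag{14}$$
The exponents $C$ that occur depend only on $N$, so $\omega^C$ is a weight for small $|\varepsilon|$. Products of tame series are tame, and so are inverses when $Z_0=1$.

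Call a corridor *admissible* if it is unbounded above and below and stays at distance at least $\frac12$ from $P\mathbb Z$. On it, $X=(X_c)$ is tame.

**Lemma 4.** On an admissible corridor, $Z'=XZ$ has a unique tame solution with $Z_0=1$. It is multiplicative:
$$Z_a(f\tilde f)=\sum_{a=b\oplus c}(Z_bf)(Z_c\tilde f)$$
for $f,\tilde f\in\mathbb C[\theta,e^{\pm i\theta}][[h]]$, modulo $h^{N+1-n_a}$.

*Proof.* Argue by induction on $n_a$. Integrate $(XZ)_a$ from the upper end if $a>0$, and from the lower end if $a<0$. Lemma 1, applied mode by mode, gives (14).

For $a\ne0$, a constant that is $O(\omega^Ce^{-ay})$ along a path unbounded in both directions is zero. This proves uniqueness. It also proves multiplicativity, because the two sides have the same $z$-derivative by induction and Leibniz's rule. ∎

By uniqueness, the solutions on two admissible paths inside one admissible corridor are restrictions of the same solution.

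Suppose two admissible paths share an arc, and let $Z,\tilde Z$ be their solutions. Then $S=\tilde Z^{-1}Z$ is constant on the arc and satisfies (14) at each of its points. It is multiplicative, since multiplicative series form a group.

If the arc is unbounded below, (14) forces $S_a=0$ for $a<0$. We then say that $S$ has *positive type*. If the arc is unbounded above, then $S_a=0$ for $a>0$, and $S$ has *negative type*.

For primitive $a$, the definitions give two facts about multiplicative series of one fixed type:

- $(S\tilde S)_a=S_a+\tilde S_a$;
- $S_a$ satisfies Leibniz's rule, so it is a vector field.

### 4.3. Two sums of one series

Let $\Gamma^\pm_{\rm left}$ be the polygonal line through $-i,-1,i$, continued downwards and upwards by rays of slope $\pm1$. Define $\Gamma^\pm_{\rm right}$ in the same way through $-i,1,i$. These paths are admissible for small complex $\varepsilon$ with $\pm\operatorname{Im}\varepsilon^2\le0$.

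Define
$$L_a^\pm=\big((Z^\pm_{\rm right})^{-1}Z^\pm_{\rm left}\big)_a,$$
evaluated at $-i$ if $a>0$ and at $i$ if $a<0$. Put
$$\ell_a^\pm=(L_a^\pm h)|_{\theta=h=0}.$$
These are continuous functions of $\varepsilon^2\neq0$ on their closed half-discs, and holomorphic inside.

For $\varepsilon^2<0$ the poles $P\mathbb Z$ are real. The corridor between corresponding paths of opposite slopes is then admissible, so
$$L_a^+=L_a^-\qquad(\varepsilon^2<0).\tag{15}$$

Each $L_a^\pm$ is local. To see this, start the integrations in Lemma 4 at $|y|=R$ instead of at infinity. The truncated paths lie in $|z|\le\sqrt2R$, so the result is even and holomorphic for $|\varepsilon|<1/R$. Lemma 1 and induction on $n_a$ give
$$e^{ay}|Z_a-Z_a^{[R]}|\le C_M(1+|a|)^{-M}R^Ce^{-(R-|y|)/2}.$$
The same estimate holds for consecutive truncations.

By Lemma 2 and (15), $L_a^+$ and $L_a^-$ have a common even Gevrey expansion $\hat L_a$. For primitive $a$ it has the form
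$$\hat L_a=e^{ia\theta}\big(\alpha_a(h)\partial_h+\nu_a(h)\partial_\theta\big),\qquad\alpha_a(0)=\hat\ell_a,\tag{16}$$
where $\alpha_a$ and $\nu_a$ contain **only even powers of $\varepsilon$**.

Reflection $z\mapsto\bar z$ shows that $\hat\ell_{-a}$ and $\hat\ell_a$ have conjugate coefficients. If $a>0$ and $n_a=1$, then
$$\ell_a^\pm=g_a\oint_{|z|=1}V'e^{iaz}dz=4\pi ia^2g_a\ne0.\tag{17}$$

**Lemma 5.** If $\hat\ell_a$ converges, then $\ell_a^+=\ell_a^-$ for small $\varepsilon>0$.

*Proof.* By (15) and Morera's theorem, $\ell_a^-$ on the first quadrant and $\ell_a^+$ on the second form a holomorphic function $F$ on an upper half-disc.

Let $f$ be the sum of $\hat\ell_a$. Optimising $M$ in Lemma 2 gives $F-f=O(e^{-c_0/|\varepsilon|})$ for some $c_0>0$. In the variable $1/\varepsilon$, this estimate holds on a whole half-plane. By the Phragmén–Lindelöf principle, $F=f$. Since $f$ is even, $\ell_a^+(\varepsilon)=F(-\varepsilon)=F(\varepsilon)=\ell_a^-(\varepsilon)$. ∎

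### 4.4. The difference of the two sums

Now let $\varepsilon>0$ and $q=e^{-2Y}$.

**Proposition 6.** Let $r,j$ be as in Lemma 3, with $n_r\le N$. Then $q^{-j}(\ell_r^+-\ell_r^-)$ has an asymptotic Laurent expansion in $\varepsilon$, whose odd part is
$$-\frac{\pi r}{8\varepsilon^3}\,\hat\ell_{r+j}\,\hat\ell_{-j}.$$

*Proof.* **Translation.** We have $t(z+P,h)=t(z,h)+\Pi(h)$, where
$$\Pi(h)=\int_0^P\Big(1+\frac{s^2h}4+\cdots\Big)dz=P-\frac{i\pi}{8\varepsilon^3}h+\cdots.\tag{18}$$
Put $(\mathcal Tf)(\theta,h)=f(\theta+\Pi(h),h)$ and $Z^{\mathcal T}=\mathcal TZ\mathcal T^{-1}$. Then $X(z+P)=X(z)^{\mathcal T}$. For fixed $a$, conjugation by $\mathcal T^{\pm1}$ has norm $O(\varepsilon^{-C}q^{\pm a})$ on $\mathcal D_a$.

**Two factorisations.** Consider paths that follow the imaginary axis and avoid each pole $lP$ by a polygonal detour through $lP-i$, $lP\mp1$ and $lP+i$. We use four of them.

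| Path | Side for $l<0$ | Side for $l\ge0$ | Solution |
|---|---|---|---|
| $\Gamma^{\rm u}$ | left | left | $Z^{\rm u}$ |
| $\Gamma^{\rm s}$ | right | right | $Z^{\rm s}$ |
| $\Gamma^+$ | left | right | $Z^+$ |
| $\Gamma^-$ | right | left | $Z^-$ |

Their common arcs define constant series $U^\pm$ of positive type and $D^\pm$ of negative type:
$$\begin{aligned}
Z^{\rm u}&=Z^+U^+,&Z^-&=Z^{\rm s}U^-&&(y\le-1),\\
Z^+&=Z^{\rm s}D^+,&Z^{\rm u}&=Z^-D^-&&(y\ge1-2Y).
\end{aligned}\tag{19}$$
On the segment $1-2Y\le y\le-1$ we obtain
$$S:=(Z^{\rm s})^{-1}Z^{\rm u}=D^+U^+=U^-D^-.\tag{20}$$
Estimate (14) at the two ends of this segment gives, for $c\ge1$,
$$|U_c^\pm|\le C_Mc^{-M}e^c,\qquad|D_{-c}^\pm|\le C_Mc^{-M}\varepsilon^{-C}(eq)^c.\tag{21}$$

**Comparison with $L^\pm$.** Through admissible corridors, the paths $\Gamma^+_{\rm right},\Gamma^+_{\rm left},\Gamma^-_{\rm left},\Gamma^-_{\rm right}$ deform respectively to $\Gamma^+,\Gamma^++P,\Gamma^-,\Gamma^-+P$.

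By uniqueness, the solution on $\Gamma^\pm+P$ is $Z^\pm(z-P)^{\mathcal T}$. The solutions $Z^{\rm u,s}$ are unchanged by this operation. So (19) expresses $(Z^\pm_{\rm right})^{-1}Z^\pm_{\rm left}$ as follows.

| | At $-i$ | At $i$ |
|---|---|---|
| Sign $+$ | $U^+((U^+)^{\mathcal T})^{-1}$ | $(D^+)^{-1}(D^+)^{\mathcal T}$ |
| Sign $-$ | $((U^-)^{\mathcal T})^{-1}U^-$ | $(D^-)^{\mathcal T}(D^-)^{-1}$ |

For primitive $a>0$, additivity gives
$$L_a^\pm=U_a^\pm-(U_a^\pm)^{\mathcal T},\qquad L_{-a}^\pm=(D_{-a}^\pm)^{\mathcal T}-D_{-a}^\pm.\tag{22}$$

Put $b=r+j$. By Lemma 3, (21) and (22),
$$U_b^\pm=L_b^\pm+O(q^{1/2}),\qquad D_{-j}^\pm=\mathcal T^{-1}L_{-j}^\pm\mathcal T+O(q^{j+1/2}).$$
Since $\mathcal Th=h$ and $e^{ir\Pi(0)}=q^r$, we also have the exact identity
$$\ell_r^\pm=(1-q^r)(U_r^\pm h)|_{\theta=h=0}.$$

**The commutator.** Take the $r$-component of (20). By minimality of $j$ and (21),
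$$U_r^+-U_r^-=U_b^-D_{-j}^--D_{-j}^+U_b^++O(q^{j+1/2}).$$
Hence the expansion of $q^{-j}(\ell_r^+-\ell_r^-)$ is
$$q^{-j}\,[\hat L_b,\mathcal T^{-1}\hat L_{-j}\mathcal T]\,h\,\big|_{\theta=h=0}.$$
By (16),
$$\mathcal T^{-1}\hat L_{-j}\mathcal T=e^{-ij\theta+ij\Pi}\big(\alpha_{-j}\partial_h+(\nu_{-j}+\Pi'\alpha_{-j})\partial_\theta\big).$$
The expansion is therefore the value at $h=0$ of
$$-ir\,\Pi'\alpha_b\alpha_{-j}+\big(\alpha_b\alpha_{-j}'-\alpha_{-j}\alpha_b'-ij\nu_b\alpha_{-j}-ib\nu_{-j}\alpha_b\big).$$
The derivatives are defined because $n_b,n_j<N$. The expression in parentheses is even in $\varepsilon$. By (18), the first term is odd and has the stated value. ∎

**Corollary 7.** For every primitive $r$ with $n_r\le N$, the series $\hat\ell_r$ is non-zero. It diverges if $n_r\ge2$.

*Proof.* Argue by induction on $n_r$. By reflection we may take $r>0$. The case $n_r=1$ is (17).

If $n_r\ge2$, then $\hat\ell_{r+j}$ and $\hat\ell_{-j}$ are non-zero by Lemma 3 and induction. So their product is non-zero. Proposition 6 gives $\ell_r^+\ne\ell_r^-$ for small $\varepsilon>0$. By Lemma 5, $\hat\ell_r$ diverges. ∎

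### 4.5. Identification with the splitting

It remains to prove
$$\sum_mc_{k,m}\varepsilon^{2m}=\frac{\hat\ell_k}{ik}.\tag{23}$$

Let $\mathcal A$ be the $\ell^1$ algebra with basis $e_a$, $n_a\le N$. Its product is $e_be_c=e_a$ if $a=b\oplus c$ and $n_a\le N$, and $e_be_c=0$ otherwise. Put $\partial_\tau e_a=iae_a$. The elements with no $e_0$-component form a nilpotent ideal $\mathfrak m$.

For $f$ satisfying (13), put $f^\circ=\sum_a([\mu^{n_a}]f_a)e_a$, where $[\mu^m]$ extracts a Taylor coefficient. The map $f\mapsto f^\circ$ respects products. We write $g$ for $(\mu g)^\circ$.

For each of the superscripts ${\rm u}$ and ${\rm s}$, the solution $Z$ extends by Lemma 4 to the corresponding corridor $\Omega$ of Section 3. Define
$$\eta=(w-\tfrac18s^2w^2)^\circ\in\mathfrak m,\qquad E(z,h)=\sum_ae_a\,(Z_a(z)h)\big|_{\theta=-t(z,h)}.$$
The substitution $h=\eta$ is well defined, because $e_a\mathfrak m^{N+1-n_a}=0$.

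Differentiate (5) in $z$, and use $v(z,\eta)=1-s^2w^\circ/4$. This gives the first equation below. The second is $Z'=XZ$:
$$\eta_z+\frac{\eta_\tau}{v(z,\eta)}=-gV',\qquad E_z+\frac{E_\tau}v=gV'E_h.$$
Thus $f=E(z,\eta)$ satisfies $f_z+f_\tau/v(z,\eta)=0$, and $f_0=0$. Inductively on $n_a$, we get $f_a'+iaf_a=0$ with $f_a=O(\omega^C)$, and hence $f_a=0$. Therefore $E^{\rm u}(z,\eta^{\rm u})=E^{\rm s}(z,\eta^{\rm s})=0$.

Evaluate at $z=-iY$. We obtain
$$E^{\rm s}(\eta^{\rm u})-E^{\rm s}(\eta^{\rm s})=-(E^{\rm u}-E^{\rm s})(\eta^{\rm u}).\tag{24}$$
Since $E^{\rm s}_0=h$ and $\eta^{\rm u}-\eta^{\rm s}=((1-B)\delta)^\circ$, the left side equals $(1+m_*)\delta^\circ$. Here $m_*\in\mathfrak m$ has norm $O(\varepsilon^{-C})$.

Call an element of $\mathcal A$ *negligible* if its components with $n_a<N$ or $a=k$ have total size $O(\varepsilon^{-C}e^{-(k+1)Y})$. Multiplication by elements of norm $O(\varepsilon^{-C})$ preserves this property.

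We have $Z^{\rm u}-Z^{\rm s}=Z^{\rm s}(S-1)$. Estimate (14), at the two ends of the segment in (20), gives
$$e^{-aY}|S_a|\le C_M|a|^{-M}\varepsilon^{-C}e^{-|a|(Y-1)}\qquad(a\ne0).$$
By the hypothesis on $k$, every $a\ne0$ with $n_a<N$ satisfies $|a|\ge k+1$. Also, (20)–(22) give $S_k=L_k^++O(q^{1/2})$. So the right side of (24) equals $-e^{-kY}\ell_k^+e_k$ plus a negligible element.

Since $\mathfrak me_k=0$, the same description holds for $\delta^\circ$, and then for $((1-B)\delta e^{ik\mathcal C})^\circ$. Formula (11) at $z=-iY$ now gives
$$[\mu^N]A_k=[\mu^N]\Upsilon_k=\frac{\ell_k^+}{ik}+O(\varepsilon^{-C}e^{-Y}).$$
This proves (23). Theorem B follows from (17) and Corollary 7. ∎

## 5. Proof of Theorem C

**Regime 1.** By Theorem B there is a least $m$ with $\chi_{1,m}\not\equiv0$. This function has finitely many zeros in $[-\mu_0,\mu_0]$. At every other $\mu$, the expansion $A_1=\chi_{1,m}(\mu)\varepsilon^{2m}+O(\varepsilon^{2m+2})$ has a non-zero leading term.

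**Regime 2.** The double Taylor series of $A_1$ in $(\mu,\varepsilon^2)$ is non-zero. After substituting $\mu=b\varepsilon^p$, its leading terms are the monomials $\mu^j\varepsilon^{2m}$ that minimise $pj+2m$. There is only one such monomial, unless $p$ corresponds to one of the finitely many compact edges of the Newton polygon. For each edge, the leading coefficient is a non-zero polynomial in $b$. We exclude its roots. By (4) and Taylor's theorem, the remainder has higher order.

**Regime 3.** Let $k_0$ be the least positive element of $G$. Every minimiser of $k+bn_k$ is at most $k_0$, so the minimiser is unique except for finitely many $b$. It satisfies $n_l>n_k$ for $0<l<k$. Theorem B gives $A_k=\mu^{n_k}\varepsilon^{2m}(c_{k,m}+o(1))$ with $c_{k,m}\ne0$.

In all three regimes, the bound in (3) makes the other harmonics exponentially smaller than the $k$-th, together with their first two derivatives in $\Phi$. Differentiating (3) gives the formula. As a function of $\Phi$, $\Delta$ has exactly $2k$ critical points per period, all non-degenerate. Since $\Phi_u\ne0$, they correspond to $2k$ transverse homoclinic orbits. ∎

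## 6. Proof of Theorem D

For $n=1$ we have $\chi_1=4\pi g_1$. Let $n\ge2$ and work in $\mathcal A$ with $N=n$. Treat the $g_a$, $a\in G$, as independent variables. Call $a\ne0$ *lower* if $n_a<n$. Every lower $a$ satisfies $|a|\ge2$.

The leading part of the inner equation, which is (5) with $s=z$, reads
$$(ia+\partial_z)\psi_a=F_a,\qquad F=\tfrac18z^2\psi_z^2-2g/z^2.$$
Let $\psi^\mp$ be its solutions that decay as $\operatorname{Re}z\to\mp\infty$. By [1, Theorem 2.4],
$$\chi_n=\lim_{z\to-i\infty}e^{iz}(\psi_1^--\psi_1^+).$$

**A residue formula.** The system has a unique formal solution in $z^{-2}\mathfrak m[[1/z]]$. In this section a hat denotes the Borel transform $(iz)^{-m-1}\mapsto\sigma^m/m!$. It turns products into convolutions, $\partial_z$ into multiplication by $-i\sigma$, and multiplication by $iz$ into $\partial_\sigma$. Thus
$$\hat\psi_a=\frac{\hat F_a}{i(a-\sigma)}.$$

By induction, $\hat F_1$ and all lower $\hat\psi_a$ are holomorphic off the real rays $|\sigma|\ge2$. They grow polynomially in closed non-real sectors. The Laplace integrals $\int e^{-iz\sigma}\hat\psi_a\,d\sigma$ along $\arg\sigma=\pm\pi/4$ are the decaying solutions $\psi_a^\mp$. Taking the residue at $\sigma=1$ gives
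$$\chi_n=2\pi\hat F_1(1).$$

**A change of variable.** Put $B=\frac14z^2\psi_z$. Let $\mathcal C\in z^{-1}\mathfrak m[[1/z]]$ be the formal solution of $\mathcal C_\tau+\mathcal C_z=B(1+\mathcal C_z)$. Invert $\zeta=z+\mathcal C$, and write the inverse as $z=\zeta e^{-\xi(\zeta)/2}$.

Consider the formal Laurent series whose negative-power part has Borel transform holomorphic in $|\sigma|<2$. They form a differential algebra. It contains all lower $\psi_a$, $\mathcal C_a$ and $\xi_a$. It also contains $\xi_1-2\mathcal C_1(\zeta)/\zeta$, which involves only lower components. Therefore, as $\sigma\uparrow1$,
$$\hat B_1=\frac{\chi_n+o(1)}{4\pi(1-\sigma)^3},\qquad
\hat{\mathcal C}_1=\frac{\chi_n+o(1)}{4\pi i(1-\sigma)^4},\qquad
\hat\xi_1=\frac{\chi_n+o(1)}{6\pi(1-\sigma)^3}.\tag{25}$$
The last formula may be differentiated, because $\hat\xi_1'$ is meromorphic at $1$.

The characteristic equations, with $w=\psi_z$, are
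$$\dot z=1-\tfrac14z^2w,\qquad\dot w=\tfrac14zw^2+4g/z^3.$$
They imply $\frac{d^2}{d\tau^2}(-2\log z)=2(1+g)/z^2$. Since $\dot\zeta=1$, this becomes
$$(\partial_\tau+\partial_\zeta)^2\xi=2\zeta^{-2}(\xi+Q),\qquad Q=(1+g)e^\xi-1-\xi.$$

**Positivity.** Put $H_a=(a-\sigma)^2\hat\xi_a$. For $n_a\ge2$, the Borel transform of the last equation gives
$$H_a''=\frac{2H_a}{(a-\sigma)^2}+2\hat Q_a,\qquad H_a(0)=H_a'(0)=0.$$
For $n_a=1$ the equation is homogeneous, with $H_a(0)=0$ and $H_a'(0)=2g_a$.

These initial value problems preserve positivity on $0<\sigma<1$. Moreover, $Q$ has non-negative coefficients as a series in $g$ and $\xi$, and it contains the term $g\xi$. By induction, every monomial corresponding to a shortest representation of $a$ has a strictly positive coefficient in $\hat\xi_a(\sigma)$. The same holds in $\hat Q_a(\sigma)$ when $n_a\ge2$. No other monomials occur.

Finally,
$$\big((1-\sigma)^2H_1'+2(1-\sigma)H_1\big)'=2(1-\sigma)^2\hat Q_1.$$
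Integrating and using (25), we obtain
$$\chi_n=4\pi\int_0^1(1-\sigma)^2\hat Q_1(\sigma)\,d\sigma.$$
This proves the positivity assertion.

**Two harmonics.** Let $G=\{\pm p,\pm q\}$. Since $n\ge2$, we have $p,q\ge2$. A shortest representation of $1$ is a solution of $lp+mq=1$ with $|l|+|m|=n$. The integers $l$ and $m$ have opposite signs, so $l-m=\pm n$, and this value determines the solution.

Modulo $p+q$ we have $(l-m)p\equiv1$. If both signs occurred, then $p+q$ would divide $2$, which is impossible. So $\chi_n$ consists of a single monomial and is non-zero. ∎
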